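\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{\,\mathrm d}
\def\iu{{\mathrm i}}
\def\cN{\mathcal N}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Oscillation of Fuchsian systems]
{An elementary proof of polynomial bounds\\ for oscillation of Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Binyamini and Yakovenko bounded the number of zeros of solutions of a
Fuchsian system of rank $n$ with $m$ poles, whose residues have real
spectra, by $R^{2^{O(n^2m)}}$. Here $R$ measures the size of the
residues and the proximity of the poles. We give a short
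self-contained proof of their theorem, which uses neither a scalar
equation with controlled coefficients nor quantifier elimination. It
rests on Rolle's theorem and on the fact that the direction of a
polynomial vector of degree $D$ travels a distance at most $\pi D$.

The proof also gives a better bound: polynomial in $n$ and $m$, linear
in the norms of the residues, and logarithmic in the reciprocal
distance between the poles.
\end{abstract}

\maketitle

\section{Zeros of solutions of Fuchsian systems}

\subsection{Fuchsian systems and the counting function}
Consider on $\C P^1$ a linear system $\d x=\Omega x$, $x\in\C^n$, whose
matrix 1-form $\Omega$ is holomorphic outside a set
$\Sigma=\{\tau_1,\dots,\tau_m\}$, $m\ge2$, and has at most simple poles
there. Such a system is called \emph{Fuchsian}. In every affine chart $t$,
\begin{equation}\label{eq:fuchs}
  \Omega=\sum_{\tau_j\ne\infty}\frac{A_j\d t}{t-\tau_j},
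\end{equation}
where $A_j$ denotes the residue at $\tau_j$. Zero residues are allowed.

We count the zeros of linear combinations $y=c\cdot x=\sum c_ix_i$ as in
\cite{BY}. Cover $\C P^1\smallsetminus\Sigma$ by finitely many simply
connected domains $U_\alpha$, each bounded by finitely many circular
arcs and segments. Let $N_\alpha$ be the supremum, over all $c\in\C^n$
and all solutions $x$ in $U_\alpha$, of the number of isolated zeros of
$c\cdot x$ in $U_\alpha$. The \emph{counting function} $\cN(\Omega)$ is
the infimum of $\sum_\alpha N_\alpha$ over all such coverings.

Distances on $\C P^1$ refer to the Fubini--Study metric
$|\mathrm dt|/(1+|t|^2)$, which has diameter $\pi/2$. Matrices carry the
operator norm (the bounds below hold a fortiori for the larger
Hilbert--Schmidt norm). Put
\[
  a=\sum_j|A_j|,\qquad \delta=\min_{i\ne j}\dist(\tau_i,\tau_j),\qquad
  R=2+a+\sum_{i\ne j}\frac1{\dist(\tau_i,\tau_j)}.
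\]
Thus $R$ is the function denoted by $R_\flat$ in \cite{BY}.

\begin{Ex}\label{ex:euler}
The system with $\Omega=\operatorname{diag}(\iu,-\iu)\d t/t$ produces the
function $\cos\log t$, whose zeros accumulate to the origin. This is why
the residues will be required to have real spectra. The system with
$\Omega=\operatorname{diag}(k,0)\d t/t$, $k\in\mathbb N$, has $a=2k$ and
produces $t^k-1$. Hence any bound must grow at least linearly in $a$.
\end{Ex}

Colliding poles can also create arbitrarily many zeros
\cite[Example~3]{BY}, so $\delta$ has to enter the bound as well.

\subsection{Polynomial bounds}
The main theorem of \cite{BY} reads as follows.

\begin{Thm}[Binyamini and Yakovenko]\label{thm:BY}
If all residues of $\Omega$ have real spectra, then $\cN(\Omega)\le R^\nu$
with an explicit exponent $\nu\le2^{O(n^2m)}$.
\end{Thm}

We prove it in a stronger form.

\begin{Thm}\label{thm:main}
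If all residues of $\Omega$ have real spectra, then
\begin{equation}\label{eq:main}
  \cN(\Omega)\le 2^{14}\,m\,(mn^4+an^2)\Bigl(n+\log_2\frac{2\pi}\delta\Bigr).
\end{equation}
In particular, Theorem~\ref{thm:BY} holds with $\nu=20+5\log_2n$.
\end{Thm}

The last assertion follows at once from \eqref{eq:main}. Indeed,
$a\le R$, $R\ge2+m(m-1)/\pi\ge m$ and
$\log_2(2\pi/\delta)\le\log_2(2\pi R)\le2R$. So
$\cN(\Omega)\le2^{17}n^5R^3\le R^{20+5\log_2n}$, because $R\ge2$.

\subsection{Earlier work and the idea of the proof}
The proof in \cite{BY} passes from the system to a scalar equation for
$y$. The leading coefficient of this equation can be arbitrarily small,
and the main difficulty is to show that the other coefficients are then
small too. This is done by the method of Grigoriev \cite{Gr}, as
simplified by Yakovenko \cite{Ya}. One treats all systems as a single
family defined over $\mathbb Q$, proves that the ratios of the norms of
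the coefficients are locally bounded, and makes the bound explicit by
effective quantifier elimination. One then needs lower bounds for
polynomials, a complex de la Vall\'ee Poussin theorem, and slits
avoiding the apparent singularities. The same method underlies
\cite{BNY}, and we know of no earlier proof of Theorem~\ref{thm:BY} that
avoids it.

We dispense with all these steps. The Wronskian of any $k$ of the
functions $c\cdot x$ is, up to a nonvanishing factor, the scalar product
of a polynomial $k$-vector $w_k$ with the exterior product of $k$
solutions. Whether it vanishes depends only on the \emph{directions} of
the two factors, so it does not matter how small $w_k$ is. The rotation
of the first factor is bounded by its degree, and that of the second by
$\int|\Omega|$. On an arc where both rotate little, we choose solutions
that make the factors coincide at one point. Then no Wronskian vanishes
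on the arc, and Rolle's theorem applies.

The ingredients are classical. The Wronskian criterion is P\'olya's
\cite{Po}, and its interpretation through curves of flags goes back at
least to Shapiro \cite{Sh}. The closest precedent is the work of Novikov
and Yakovenko \cite{NY} (see also the survey \cite{NY2}). They combine
Wronskians with Crofton's formula to bound the oscillation of a spatial
curve in terms of its integral Frenet curvatures. For sums of powers of
polynomials the Wronskians are themselves rational up to nonvanishing
factors, which is used in \cite{BKLNZ} to obtain polynomial bounds. The
new point here is Lemma~\ref{lem:real}, which covers arbitrary rational
systems.

Near the poles we follow the known route. We double the system as in
\cite[\S4.4]{BY} and apply Petrov's trick \cite{Pe} in the form due to
Roitman and Yakovenko \cite{RY}, see also \cite[\S4.3]{BY}. This part is
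reproved in full, and no result of the cited papers is assumed.

\section{From rational systems to nonvanishing Wronskians}

Everything in this section is real. Its goal is the following estimate.

\begin{Lem}\label{lem:real}
Let $A=P/Q$, where $P$ is a real $\ell\times\ell$ matrix polynomial and
$Q$ a real polynomial, both of degree at most $d$, $d\ge1$. Let
$I\subseteq\R$ be an open interval, possibly unbounded, on which $Q$ does
not vanish. If $x'=Ax$ on $I$ and $c\in\R^\ell$, then $y=c\cdot x$ either
vanishes identically or has at most
\[
  d\ell^4+\ell^2\int_I|A(s)|\d s
\]
distinct zeros in $I$.
\end{Lem}

\subsection{Two classical facts}
We write $W$ for the Wronskian.

\begin{Lem}[P\'olya]\label{lem:polya}
Let $y_1,\dots,y_r,y$, $r\ge1$, be real analytic on an open interval.
Suppose that $W(y_1,\dots,y_k)$ has no zeros for $k=1,\dots,r$ and that
$W(y_1,\dots,y_r,y)\equiv0$. Then $y\equiv0$ or $y$ has at most $r-1$
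zeros.
\end{Lem}

\begin{proof}
Put $\tilde f=(f/y_1)'$, so that
$W(y_1,f_1,\dots,f_k)=y_1^{k+1}W(\tilde f_1,\dots,\tilde f_k)$. If
$\tilde y\equiv0$, which is always the case for $r=1$, then $y$ is a
constant multiple of the nonvanishing function $y_1$. Otherwise
induction on $r$, applied to $\tilde y_2,\dots,\tilde y_r,\tilde y$, shows
that $\tilde y$ has at most $r-2$ zeros. By Rolle's theorem $y/y_1$ has
at most $r-1$.
\end{proof}

\begin{Lem}[Crofton]\label{lem:crofton}
Let $w\not\equiv0$ be a polynomial of degree at most $D$ with values in a
Euclidean space, and let $u=w/|w|$. Then
$\int_{\{w\ne0\}}|u'(s)|\d s\le\pi D$.
\end{Lem}

\begin{proof}
Take points $s_0<\dots<s_p$ at which $w\ne0$, and let $\theta_i$ be the
angle between $w(s_{i-1})$ and $w(s_i)$. For a uniformly distributed unit
vector $\eta$, the polynomial $\langle\eta,w\rangle$ has opposite signs
at $s_{i-1}$ and $s_i$ with probability $\theta_i/\pi$. It changes sign
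at most $D$ times, so taking expectations gives $\sum\theta_i\le\pi D$.
The length of the spherical curve $u$ does not exceed the supremum of
these sums.
\end{proof}

\subsection{Wronskians as scalar products}
We keep the notation of Lemma~\ref{lem:real} and assume $c\ne0$. Define
vector polynomials $\alpha_k$ of degree at most $kd$ by
\[
  \alpha_0=c,\qquad
  \alpha_{k+1}=Q\alpha_k'-kQ'\alpha_k+P^{\mathsf T}\alpha_k .
\]
By induction, $(c\cdot x)^{(k)}=Q^{-k}\alpha_k\cdot x$ for every solution
$x$. The exterior product
\[
  w_k=\alpha_0\wedge\dots\wedge\alpha_{k-1}
\]
is a polynomial of degree at most $D_k=dk(k-1)/2$ with values in
$\bigwedge^k\R^\ell$. We give this space its usual scalar product,
$\langle p_1\wedge\dots\wedge p_k,\,q_1\wedge\dots\wedge q_k\rangle
=\det(p_i\cdot q_j)$. Then for any solutions $x^1,\dots,x^k$,
\begin{equation}\label{eq:wronskian}
  W(c\cdot x^1,\dots,c\cdot x^k)
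  =Q^{-k(k-1)/2}\,\langle w_k,\;x^1\wedge\dots\wedge x^k\rangle .
\end{equation}

Let $r$ be the largest index with $w_r\not\equiv0$, so $1\le r\le\ell$.
The set $S$ of zeros of $w_r$ in $I$ has at most $D_r$ points. On
$I\smallsetminus S$ none of $w_1,\dots,w_r$ vanishes, and there we put
\[
  u_k=w_k/|w_k|,\qquad \kappa=\ell\,|A|+\sum_{k=1}^r|u_k'|.
\]

\subsection{Nonoscillation on short intervals}

\begin{Lem}\label{lem:short}
Let $J\subseteq I\smallsetminus S$ be an open interval with
$\int_J\kappa\d s\le1$, and let $x$ be a solution with
$y=c\cdot x\not\equiv0$. Then $y$ has at most $r-1$ zeros in $J$.
\end{Lem}

\begin{proof}
Fix $s_0\in J$, and let $x^1,\dots,x^r$ be the solutions with the initial
values $x^j(s_0)=\alpha_{j-1}(s_0)$. For $k\le r$ the $k$-vector
$v_k=x^1\wedge\dots\wedge x^k$ satisfies
\[
  v_k(s_0)=w_k(s_0)\ne0,\qquad v_k'=A^{[k]}v_k .
\]
Here $A^{[k]}$ is the restriction of
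$\sum1\otimes\dots\otimes A\otimes\dots\otimes1$ (a sum of $k$ terms) to
antisymmetric tensors, so $|A^{[k]}|\le k|A|$. Hence $v_k$ never
vanishes, and its direction moves on the unit sphere with speed at most
$\ell|A|$. The direction of $w_k$ starts from the same point and moves
with speed $|u_k'|$. Throughout $J$ the angle between $v_k$ and $w_k$ is
therefore at most $\int_J\kappa\d s\le1<\pi/2$.

Put $y_j=c\cdot x^j$. By \eqref{eq:wronskian}, $W(y_1,\dots,y_k)$ has no
zeros in $J$ for $k\le r$. By the same formula $W(y_1,\dots,y_r,y)\equiv0$,
since $w_{r+1}\equiv0$. As $y$ is analytic, it is not identically zero on
$J$, and Lemma~\ref{lem:polya} gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:real}]
We may assume that $y\not\equiv0$ and $\int_I|A|\d s<\infty$. By
Lemma~\ref{lem:crofton},
\[
  \int_{I\smallsetminus S}\kappa\d s
  \le\ell\int_I|A|\d s+\pi\sum_{k=1}^\ell D_k
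  =\ell\int_I|A|\d s+\frac{\pi d}6(\ell^3-\ell).
\]
Cut $I$ at the points of $S$. Then cut each resulting interval $J$ into
at most $1+\int_J\kappa\d s$ parts to which Lemma~\ref{lem:short}
applies. The total number $p$ of parts satisfies
\[
  p\le1+\frac d2\,\ell(\ell-1)+\frac{\pi d}6(\ell^3-\ell)+\ell\int_I|A|\d s
  \le d\ell^3+\ell\int_I|A|\d s .
\]
Each part contains at most $\ell-1$ zeros, and there are $p-1$ cut points.
So $y$ has fewer than $p\ell$ zeros.
\end{proof}

\section{Counting complex zeros}

We return to the Fuchsian system \eqref{eq:fuchs} and abbreviate
\[
  E=mn^4+an^2 .
\]

\subsection{Increment of the argument along circles}
It is convenient to allow zeros on contours. Let $f\not\equiv0$ be
analytic along a compact circular arc or segment $\gamma$ with parameter
$s$. Factoring out the zeros, we can write $f=h(s)e^{\iu\theta(s)}$ on
$\gamma$, where $h$ and $\theta$ are real analytic and $h$ may change
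sign. Denote by $\Delta_\gamma f$ the increment of $\theta$. It does not
change when $f$ is multiplied by a nonzero constant, and it has two
standard properties.
\begin{enumerate}
\item[(a)] \emph{If $\Im f$ has $q$ isolated zeros in the interior of
$\gamma$, then $|\Delta_\gamma f|\le\pi(q+1)$.} Indeed,
$\Im f=h\sin\theta$. Either $\theta$ is constant, or each multiple of
$\pi$ strictly between its end values gives an isolated zero.
\item[(b)] \emph{If $f$ is holomorphic near the closure of an open disk or
rectangle $U$, then it has at most $\frac1{2\pi}\Delta_{\partial U}f$ zeros
in $U$.} Apply the argument principle to the contour indented into $U$
around each boundary zero. In the limit, each indentation makes a
negative contribution.
\end{enumerate}

\begin{Lem}\label{lem:circle}
Let $C$ be a circle of Fubini--Study radius $\rho$ with
$\dist(C,\Sigma)\ge\rho$, and let $\gamma$ be one turn around $C$ from any
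starting point. Then every combination $y=c\cdot x\not\equiv0$, continued
along $\gamma$, satisfies $|\Delta_\gamma y|\le33\pi E$.
\end{Lem}

\begin{proof}
Let $p\in C$, and rotate the sphere so that $p$ becomes $t=0$. Then
$|\tau_j|=\tan\dist(p,\tau_j)\ge\rho$. By \eqref{eq:fuchs}, the value of
$\Omega$ on a unit tangent vector at $p$ has norm at most $a/\rho$. The
length of $C$ is at most $2\pi\rho$, so $\int_C|\Omega|\le2\pi a$.

Now choose an affine chart $s$ in which $C=\R\cup\{\infty\}$ and $\gamma$
starts at $\infty$. In this chart the poles $\sigma_j$ are finite and
nonreal, and
\[
  \Omega=A(s)\d s,\qquad A(s)=\sum_j\frac{A_j}{s-\sigma_j},\qquad
  \int_\R|A(s)|\d s\le2\pi a .
\]
For real $s$, regard $x'=A(s)x$ as a system in $\R^{2n}$. This preserves
the operator norm. The real system satisfies the assumptions of
Lemma~\ref{lem:real} with $Q=\prod_j(s-\sigma_j)(s-\bar\sigma_j)$, $d=2m$
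and $\ell=2n$, and $\Im y$ is a real linear combination of the components
of its solution. Hence $\Im y$ has at most $32mn^4+8\pi an^2\le32E$
isolated zeros on $\R$, and (a) applies.
\end{proof}

The lemma makes no assumption on the spectra or on the distances between
the poles.

\subsection{Symmetrization at a singular point}\label{sec:symm}
Fix a point of $\Sigma$ and rotate the sphere so that it becomes $t=0$.
Denote the residue there by $A_0$, and assume that its spectrum is real.
In the coordinate $z=\log t$, the punctured disk of radius $\delta/2$
around the origin lifts to the half-plane $\Re z<b$, where
$b=\log\tan(\delta/2)$.

Let $\Omega^\dag$ be obtained from \eqref{eq:fuchs} by conjugating all
$A_j$ and $\tau_j$. The Fuchsian form
$\widehat\Omega=\Omega\oplus\Omega^\dag$ has size $2n$ and at most $2m$
poles, and the norms of its residues add up to at most $2a$. Its value of
$E$ is thus at most $32E$. Its nonzero poles are at distance at least
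$\delta$ from the origin, so Lemma~\ref{lem:circle} applies to
$\widehat\Omega$ and every circle of radius $\rho\le\delta/2$ centered
there.

Fix $c\in\C^n$. Let $V$ be the space of functions
$f(z)=c\cdot x^1(z)+\bar c\cdot x^2(z)$, where $(x^1,x^2)$ runs over the
solutions of the doubled system, written in the coordinate $z$ near the
closed half-plane $\Re z\le b$. Then $\dim V\le2n$, and $V$ contains
$c\cdot x$ for every solution $x$ of the original system. It has the
following properties.
\begin{enumerate}
\item[(i)] \emph{$V$ is invariant under the reflection
$f^\dag(z)=\overline{f(\bar z)}$.} Indeed, if $(x^1,x^2)$ is a solution,
so is $\bigl((x^2)^\dag,(x^1)^\dag\bigr)$.
\item[(ii)] \emph{$V$ is invariant under the shift $Tf(z)=f(z+2\pi\iu)$,
and the eigenvalues of $T$ on $V$ have modulus one.} Indeed, the matrix of
the doubled system in the coordinate $z$ is $2\pi\iu$-periodic and equals
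$A_0\oplus\bar A_0+O(e^{\Re z})$. For each real $b'\le b$, the transfer
matrix from $b'$ to $b'+2\pi\iu$ represents the shift on the space of
solutions. As $b'\to-\infty$ it tends to
$\exp\bigl(2\pi\iu(A_0\oplus\bar A_0)\bigr)$. So the shift has the same
eigenvalues as this limit, and they have modulus one. The same holds on
$V$, which is a quotient of the space of solutions.
\item[(iii)] \emph{If $f\in V$ is nonzero and $\gamma$ is a vertical
segment of length $2\pi$ in $\Re z\le b$, then $|\Delta_\gamma f|\le\pi B$,
where $B=33\cdot32E=1056E$.} This is Lemma~\ref{lem:circle} for
$\widehat\Omega$.
\end{enumerate}

\subsection{Counting zeros in sectors}

\begin{Lem}\label{lem:petrov}
A nonzero function $f\in V$ has at most $(2n+1)(2B+1)$ zeros in the
half-strip $\{\Re z<b,\ |\Im z|<2\pi\}$.
\end{Lem}

\begin{proof}
Fix $b'<b$. For nonzero $f\in V$, let $N(f)$ be the number of its zeros in
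the rectangle $\{b'<\Re z<b,\ |\Im z|<2\pi\}$. It suffices to bound $N(f)$
independently of $b'$. Let $Z(f)\le N(f)$ be the number of distinct zeros
in the real interval $(b',b)$, and set $Z(0)=0$. Call $f$ \emph{real} if
$f^\dag=f$. For $g\in V$ write $\mathbf Ig=(g-g^\dag)/2\iu$. By (i) this is
a real element of $V$, and it equals $\Im g$ on the real axis.

We apply (b) to the rectangle. By (iii), the two vertical sides
contribute at most $4\pi B$ in total. The values of $f$ on the horizontal
sides are those of $Tf$ and $T^{-1}f$ on $[b',b]$. So (a) gives, for any
$\mu\in\C$ with $|\mu|=1$,
\begin{equation}\label{eq:rect}
  N(f)\le2B+1+\tfrac12Z\bigl(\mathbf I(\bar\mu Tf)\bigr)
             +\tfrac12Z\bigl(\mathbf I(\mu T^{-1}f)\bigr).
\end{equation}
If $f$ is real, then $(Tf)^\dag=T^{-1}f$, and hence
$\mathbf I(\bar\mu Tf)=-\mathbf I(\mu T^{-1}f)=\mathbf P_\mu f$, where
\[
  \mathbf P_\mu=\frac{\bar\mu T-\mu T^{-1}}{2\iu}
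  =\frac{\bar\mu}{2\iu}\,T^{-1}(T+\mu)(T-\mu).
\]
Thus for every real $f\in V$ the function $\mathbf P_\mu f$ is again real,
and
\begin{equation}\label{eq:step}
  Z(f)\le2B+1+Z(\mathbf P_\mu f).
\end{equation}
By (ii) we may let $\mu$ run through the eigenvalues of $T$ on $V$, taken
with multiplicities. The product of these at most $2n$ commuting operators
$\mathbf P_\mu$ is zero by the Cayley--Hamilton theorem. Iterating
\eqref{eq:step}, we get $Z(f)\le2n(2B+1)$ for all real $f\in V$. Inserting
this into \eqref{eq:rect} with $\mu=1$ gives $N(f)\le(2n+1)(2B+1)$ for all
nonzero $f\in V$.
\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:main}}
The punctured disk of radius $\delta/2$ around each point of $\Sigma$ is
covered by two slit disks, $-\pi<\arg t<\pi$ and $0<\arg t<2\pi$ in the
chart of \S\ref{sec:symm}. Both lift to the half-strip of
Lemma~\ref{lem:petrov}. So for each of these $2m$ domains
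\[
  N_\alpha\le(2n+1)(2112E+1)\le6339\,nE .
\]

The rest of the sphere is the union of the layers
\[
  K_\lambda=\{p:\lambda\le\dist(p,\Sigma)<2\lambda\},\qquad
  \lambda=\delta/2,\ \delta,\ 2\delta,\dots,\qquad\lambda\le\pi/2 .
\]
There are at most $\log_2(2\pi/\delta)$ of them. In each layer choose a
maximal set of points at mutual distances at least $\lambda/2$. The open
disks of radius $\lambda/2$ around these points cover $K_\lambda$. Their
closures avoid $\Sigma$, and their boundaries are at distance at least
$\lambda/2$ from it. By Lemma~\ref{lem:circle} and (b), $N_\alpha\le17E$
for each such disk.

It remains to count these disks. The concentric disks of radius
$\lambda/4$ are disjoint and lie within distance $9\lambda/4$ of $\Sigma$.
A disk of radius $\rho\le\pi/2$ has area $\pi\sin^2\rho$. Hence any disk
of radius $\rho$ has area at most $\pi\rho^2$, and at least
$\pi(0.9\rho)^2$ if $\rho\le\pi/8$. Comparing areas, we find at most
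$100m$ disks in each layer. Altogether,
\[
  \cN(\Omega)\le2m\cdot6339\,nE+100m\cdot17E\,\log_2\frac{2\pi}\delta
  \le2^{14}\,mE\Bigl(n+\log_2\frac{2\pi}\delta\Bigr),
\]
which is \eqref{eq:main}.\qed

\end{document}
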